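\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\bC{\mathbb{C}}
\def\bN{\mathbb{N}}
\def\bZ{\mathbb{Z}}
\def\bK{\mathbb{K}}
\def\bT{\mathbb{T}}
\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}
\def\cF{\mathcal{F}}
\def\Tr{\operatorname{Tr}}
\def\tr{\operatorname{tr}}
\def\sgn{\operatorname{sgn}}
\def\ffi{\varphi}

\begin{document}

\centerline{\LARGE Pusz--Woronowicz functional calculus and}
\medskip
\centerline{\LARGE Pe\l czy\'nski's problem on nuclear spaces}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
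\end{center}

\begin{abstract}
Pe\l czy\'nski asked in 1970 whether every complemented subspace of a nuclear Fr\'echet space
with a basis has a basis. We show that the answer is negative, for real and for complex scalars.
We construct a nuclear K\"othe space which is the direct sum of two closed subspaces, on neither
of which the identity is the pointwise limit of a sequence of finite rank projections. Thus the
summands have no basis and not even a finite-dimensional decomposition. We also show that this
cannot happen when the K\"othe matrix is regular: every complemented subspace then has a
finite-dimensional decomposition. The positive result comes from a way of turning any Hilbert
space operator into an idempotent by the Pusz--Woronowicz functional calculus. The counterexample
comes from an idempotent that carries a non-zero Chern number.
\end{abstract}

\tableofcontents

\section{Introduction}\label{Sec-1}

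A complemented subspace of a Fr\'echet space with a basis inherits finite rank operators that
converge pointwise to the identity, namely the compressions of the partial sum projections.
These compressions are no longer projections. Whether they can be repaired is a delicate question
for nuclear spaces. The topology of such a space is given by Hilbert norms, and each single norm
offers plenty of orthogonal projections, but the repair has to respect all the norms at once.

Grothendieck's basis problem for nuclear Fr\'echet spaces was solved in the negative by Mityagin
and Zobin \cite{MZ}; see also \cite{DM}. Later Dubinsky \cite{Du} found such a space without the
bounded approximation property. Before these examples were known, Pe\l czy\'nski \cite{Pe} had
raised the following problem.
\begin{quote}
\emph{Does every complemented subspace of a nuclear Fr\'echet space with a basis have a basis?}
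\end{quote}
The known answers are affirmative and concern special ambient spaces. Mityagin and Henkin
\cite{MH} treated power series spaces of finite type, Dubinsky and Vogt \cite{DV} tame power
series spaces of infinite type, and Dronov and Kaplitskii \cite{DK} nuclear K\"othe spaces of class
$(d_1)$ with a regular matrix; see also \cite{Kr}. We know of no earlier solution of the general problem.

For regular K\"othe matrices we use the functional calculus of Pusz and Woronowicz \cite{PW} (PW for short), in
the operator form developed by Hiai, Ueda and Wada \cite{HUW}. Two positive operators $A,B$ are
written as $A=T^*RT$ and $B=T^*(I-R)T$ with $0\le R\le I$ and $T$ of dense range, and one sets
\begin{align}\label{F-1.1}
\phi(A,B):=T^*\phi(R,I-R)T
\end{align}
for a homogeneous Borel function $\phi$. In this way a non-commuting pair is handled through
commuting operators on another space. The norms of a subspace $E$ of a K\"othe space have a
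representation of the same shape. They are the compressions to $E$ of a commuting family of
diagonal weights, except that the inclusion of $E$ does not have dense range. For two norms, the PW
construction replaces such a representation with one of dense range. Pe\l czy\'nski's problem asks
for the same replacement for a whole sequence of norms, up to equivalence.

The paper has two parts.

(1)\enspace
We apply \eqref{F-1.1} with a discontinuous $\phi$ to correct an arbitrary operator to an
idempotent, with a universal bound (Theorem \ref{T-3.1}). If the K\"othe matrix is regular, then the
correction can be carried out in one well-chosen norm and is automatically under control in all
the others. It follows that every complemented subspace has a finite-dimensional decomposition
(Theorem \ref{T-4.2}). No condition such as $(d_1)$ is needed.

(2)\enspace
Without regularity there is an obstruction. It is an alternating trace of compressions of commuting
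multipliers and, like \eqref{F-1.1}, it is computed in the commuting picture. It vanishes for finite
rank projections, and for suitable weights it passes to pointwise limits. On the other hand, it does
not vanish for a certain translation invariant projection on $\bZ^4$. This leads to our main result
(Theorem \ref{T-7.3}): there is a complemented subspace of a nuclear K\"othe space that has no basis
and no finite-dimensional decomposition.

The alternating trace is borrowed from the theory of the quantum Hall effect, where it is the real
space formula for a Chern number \cite{ASS,BES,Ki,PLB}. In that theory a non-zero Chern number is
known to rule out well-localized orthonormal bases \cite{Th,MMP,LT}. What we add is a K\"othe matrix
for which continuity alone forces the required localization on \emph{every} pointwise convergent
sequence of operators. As in \cite{MZ,DM}, the matrix has one block for each increasing tuple of
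indices of norms.

Section \ref{Sec-2} fixes the notation for K\"othe spaces. Section \ref{Sec-3} contains the
construction of idempotents, which is applied to regular matrices in Section \ref{Sec-4}. In Section
\ref{Sec-5} we introduce the alternating trace and evaluate it on a lattice. The K\"othe space is
defined in Section \ref{Sec-6}, and the main theorem is proved in Section \ref{Sec-7}.

\section{Preliminary on K\"othe spaces}\label{Sec-2}

The scalar field $\bK$ is $\bR$ or $\bC$. A projection is a continuous idempotent, not necessarily
orthogonal. Let $\cI$ be a countable set, let $d\in\bN$, and let $0<a_1(i)\le a_2(i)\le\cdots$ for
$i\in\cI$. The \emph{K\"othe space} $\lambda$ with matrix $(a_p(i))$ consists of all
$\xi:\cI\to\bK^d$ such that
\[
\|\xi\|_p^2:=\sum_{i\in\cI}a_p(i)^2|\xi(i)|^2<\infty,\qquad p\in\bN.
\]
Allowing $d>1$ only amounts to repeating each weight $d$ times. This is a Fr\'echet space, and the
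coordinate vectors form a basis of it. By the Grothendieck--Pietsch criterion (see \cite{MV}),
$\lambda$ is nuclear if and only if
\begin{align}\label{F-2.1}
\text{for every $p$ there is a $q$ with}\quad\sum_{i\in\cI}\frac{a_p(i)}{a_q(i)}<\infty.
\end{align}
An operator $T$ on $\lambda$ has matrix entries $T(i,j)\in M_d(\bK)$. We write $\tr$ for the trace of
a matrix and $\Tr$ for the trace of a finite rank operator.

\begin{definition}\label{D-2.1}
A Fr\'echet space $E$ has the \emph{$\pi$-property} if there are finite rank projections $\Pi_k$
($k\in\bN$) on $E$ with $\Pi_k\xi\to\xi$ for all $\xi\in E$. It has a \emph{finite-dimensional
decomposition} if these can be chosen with $\Pi_k\Pi_l=\Pi_{\min\{k,l\}}$.
\end{definition}

The partial sum projections of a basis give a finite-dimensional decomposition. Hence a space
without the $\pi$-property has no basis.

\begin{definition}\label{D-2.2}
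A matrix $M:\cI\times\cI\to[0,\infty)$ is \emph{admissible} if there are constants $C_p$ and a map
$\ffi:\bN\to\bN$ such that
\[
M(i,j)\le C_p\,\frac{a_{\ffi(p)}(j)}{a_p(i)},\qquad i,j\in\cI,\ p\in\bN.
\]
We call $\ffi$ a \emph{modulus} of $M$, and we always take it increasing with $\ffi(p)>p$.
\end{definition}

\begin{lemma}\label{L-2.3}
Let $\lambda$ be nuclear.
\begin{itemize}
\item[\rm(1)] Sums and matrix products of two admissible matrices are admissible.
\item[\rm(2)] If continuous operators $T_k$ on $\lambda$ converge pointwise, then
$M(i,j):=\sup_k\|T_k(i,j)\|$ is admissible.
\end{itemize}
\end{lemma}

\begin{proof}
(1)\enspace
Only products need comment. Let $M,M'$ have a common modulus $\ffi$ and common constants. Given $p$,
choose $q$ with $\sum_la_{\ffi(p)}(l)/a_q(l)<\infty$. Then
\[
\sum_lM(i,l)M'(l,j)\le C_pC_q\,\frac{a_{\ffi(q)}(j)}{a_p(i)}\sum_l\frac{a_{\ffi(p)}(l)}{a_q(l)}.
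\]

(2)\enspace
The Banach--Steinhaus theorem gives $\|T_k\xi\|_p\le C_p\|\xi\|_{\ffi(p)}$ uniformly in $k$. Apply
this to vectors supported at $j$.
\end{proof}

\section{Idempotents from the PW-functional calculus}\label{Sec-3}

Let $\cH$ be a real or complex Hilbert space. We need \eqref{F-1.1} only when $A+B$ is invertible.
In this case
\[
T=(A+B)^{1/2},\qquad R=T^{-1}AT^{-1},\qquad I-R=T^{-1}BT^{-1};
\]
see \cite[Lemma 4.3 and (4.5)]{HUW}. Take $\phi(x,y):=x+y$ for $x\ge y$ and $\phi(x,y):=0$ for $x<y$.
Then $\phi(A,B)=TFT$, where $F:=\chi_{[1/2,1]}(R)$, and
\begin{align}\label{F-3.1}
e(A,B):=\phi(A,B)(A+B)^{-1}=TFT^{-1}
\end{align}
is an idempotent.

\begin{theorem}\label{T-3.1}
Let $Z\in B(\cH)$ and $Z':=I-Z$. There is a $W\in B(\cH)$ with $\|W\|\le4$ such that
\begin{align}\label{F-3.2}
ZW+WZ-W+WZZ'W=I.
\end{align}
Moreover, $e(ZZ^*,Z'Z'^*)=Z+ZZ'W$.
\end{theorem}

\begin{proof}
Put $A:=ZZ^*$ and $B:=Z'Z'^*$. Since $Z^*+Z'^*=I$, we have $A+B\ge\frac12I$. So $e:=e(A,B)$ is
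defined and $\|T^{-1}\|\le\sqrt2$. Let
\[
g(s):=\frac{\chi_{[1/2,1]}(s)}{s},\qquad\tilde g(s):=\frac{\chi_{[0,1/2)}(s)}{1-s},
\]
each understood to be $0$ where its numerator is $0$, and define
\[
X:=Z^*T^{-1}g(R)T^{-1},\qquad Y:=Z'^*T^{-1}\tilde g(R)T^{-1}.
\]
Since $\|Z^*T^{-1}\xi\|=\|R^{1/2}\xi\|$, we get $\|X\|\le\|R^{1/2}g(R)\|\,\|T^{-1}\|\le2$. In the
same way $\|Y\|\le2$. From $AT^{-1}=TR$, $BT^{-1}=T(I-R)$ and \eqref{F-3.1} we obtain
\[
ZX=e,\qquad Z'Y=I-e,\qquad Xe=X,\qquad Ye=0.
\]
Set $W:=X-Y$. Then $X=ZX+Z'X=I-Z'Y+Z'X=I+Z'W$, and hence $e=ZX=Z+ZZ'W$. The identity $We=X$ now reads
$WZ+WZZ'W=I+Z'W$, which is \eqref{F-3.2}.
\end{proof}

In the next statement the uncontrolled operator $W$ has the defect $S-S^2$ on both of its sides.
This is what will allow us to change norms.

\begin{corollary}\label{C-3.2}
Let $S\in B(\cH)$ and $D:=S-S^2$. There is a $W\in B(\cH)$ with $\|W\|\le4$ such that
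\begin{align}\label{F-3.3}
\Pi:=S+(2S-I)D+(3I+4D)DWD
\end{align}
is an idempotent.
\end{corollary}

\begin{proof}
Apply Theorem \ref{T-3.1} to $Z:=3S^2-2S^3=S+(2S-I)D$. Here $Z'=(I-S)^2(I+2S)$, so that
$ZZ'=UD=DU$ with $U:=(3I+4D)D$. Both $U$ and $D$ commute with $Z$, and $\Pi=Z+UWD$. By \eqref{F-3.2},
\[
\Pi^2=Z^2+U(ZW+WZ+WZZ'W)D=Z^2+U(I+W)D=Z+UWD.\qedhere
\]
\end{proof}

\begin{remark}\label{R-3.3}
Without the norm bound, the existence of such idempotents is the exchange property of the ring
$B(\cH)$; see \cite{Ni}, and \cite{KLN} for its two-sided form. The PW-functional calculus supplies
a bound that depends neither on $S$ nor on $\dim\cH$.
\end{remark}

\section{Complemented subspaces in the regular case}\label{Sec-4}

In this section $\cI=\bN$, $d=1$, and the matrix is \emph{regular}, that is, $a_p(i)/a_{p+1}(i)$ is
non-increasing in $i$ for every $p$. Let $\lambda$ be nuclear, let $P$ be a projection on $\lambda$,
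and put $E:=P\lambda$. Passing to a subsequence of the norms and multiplying them by constants
preserves regularity. So we may number the norms by $p=0,1,2,\dots$ and assume that
\begin{align}\label{F-4.1}
\|P\xi\|_p\le\|\xi\|_{p+1},\qquad a_{p+1}\ge2a_p,\qquad
\lim_{i\to\infty}\frac{a_p(i)}{a_{p+1}(i)}=0.
\end{align}
Call a finite rank operator on $E$ \emph{smoothing} if it is continuous from $(E,\|\cdot\|_0)$ to
its range.

\begin{proposition}\label{P-4.1}
There are smoothing projections $\Pi_\tau$ $(\tau\in\bN)$ on $E$ such that
\begin{align}\label{F-4.2}
\|(\Pi_\tau-I)\xi\|_p\le\delta_p(\tau)\|\xi\|_{p+12},\qquad\xi\in E,
\end{align}
where $\delta_p(\tau)\to0$ as $\tau\to\infty$ for every $p$.
\end{proposition}

\begin{proof}
Fix $\tau$ and write $w_p:=a_p(\tau)$. Let $Q$ be the coordinate projection onto $\{i\le\tau\}$, and
$Q^\perp:=I-Q$. Regularity gives
\begin{align}\label{F-4.3}
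\|Q\xi\|_q\le\frac{w_q}{w_p}\|\xi\|_p,\qquad\|Q^\perp\xi\|_p\le\frac{w_p}{w_q}\|\xi\|_q
\qquad(p\le q).
\end{align}
Let $S:=PQ|_E$, so that $I-S=PQ^\perp|_E$ and $D:=S-S^2=PQPQ^\perp|_E$. We claim that
\begin{align}\label{F-4.4}
\|D\xi\|_p\le\frac{w_{p+2}}{w_q}\|\xi\|_{q+1}\qquad\text{for all }p,q\ge0,\ \xi\in E.
\end{align}
Indeed, $\|D\xi\|_p\le\|QPQ^\perp\xi\|_{p+1}$. If $q\le p+1$, this is at most
$(w_{p+1}/w_q)\|PQ^\perp\xi\|_q\le(w_{p+1}/w_q)\|\xi\|_{q+1}$. If $q\ge p+2$, it is at most
$\|Q^\perp\xi\|_{p+2}\le(w_{p+2}/w_q)\|\xi\|_q$.

Next we select a norm near which the sequence $(w_p)$ grows almost as slowly as it ever does. Let
$\mu:=\inf_{s\ge0}w_{s+3}/w_s$. As $\mu>1$, there is an $r\ge1$ with $w_{r+2}/w_{r-1}\le\mu^2$. Hence
\begin{align}\label{F-4.5}
\frac{w_{r+2}}{w_{r-1}}\le\frac{w_{p+9}}{w_{p+3}}\qquad\text{for all }p\ge0.
\end{align}
Let $\cH$ be the completion of $(E,\|\cdot\|_r)$. The operators $S$ and $D$ extend boundedly to
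$\cH$, with ranges in the finite-dimensional subspace $PQ\lambda$ of $E$. By continuity,
\eqref{F-4.4} with $q=r-1$ holds for all $\xi\in\cH$. Take $W$ and $\Pi$ from Corollary
\ref{C-3.2}, and let $\Pi_\tau:=\Pi|_E$. By \eqref{F-3.3}, $\Pi_\tau$ takes values in $PQ\lambda$ and
factors through $Q$. It is therefore a smoothing projection on $E$.

Using \eqref{F-4.4} twice and then \eqref{F-4.5}, we find
\[
\|DWD\xi\|_p\le\frac{w_{p+2}}{w_{r-1}}\cdot4\cdot\frac{w_{r+2}}{w_{p+9}}\|\xi\|_{p+10}
\le4\,\frac{w_{p+2}}{w_{p+3}}\|\xi\|_{p+10}.
\]
Furthermore, \eqref{F-4.1}, \eqref{F-4.3} and \eqref{F-4.4} give
\begin{gather*}
\|(I-S)\xi\|_p\le\frac{w_{p+1}}{w_{p+2}}\|\xi\|_{p+2},\qquad
\|D\xi\|_{p+1}\le\frac{w_{p+3}}{w_{p+4}}\|\xi\|_{p+5},\\
\|(2S-I)\xi\|_p\le2\|\xi\|_{p+1},\qquad\|(3I+4D)\xi\|_p\le7\|\xi\|_{p+2}.
\end{gather*}
Substituting in \eqref{F-3.3}, we obtain \eqref{F-4.2} with
\[
\delta_p(\tau):=\frac{w_{p+1}}{w_{p+2}}+2\,\frac{w_{p+3}}{w_{p+4}}+28\,\frac{w_{p+4}}{w_{p+5}},
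\]
which tends to $0$ by \eqref{F-4.1}.
\end{proof}

The passage to commuting projections is a perturbation argument of the kind used by Johnson
\cite{Jo} for Banach spaces.

\begin{theorem}\label{T-4.2}
Every complemented subspace of a nuclear K\"othe space with a regular matrix has a
finite-dimensional decomposition.
\end{theorem}

\begin{proof}
Let $U$ be a smoothing projection on $E$. For large $\tau$ the operator $U\Pi_\tau|_{UE}$ on the
finite-dimensional space $UE$ has an inverse $G_\tau$, and $G_\tau\to I$. Put
$V_\tau:=\Pi_\tau G_\tau U\Pi_\tau$. One checks directly that
\[
V_\tau^2=V_\tau=\Pi_\tau V_\tau=V_\tau\Pi_\tau,\qquad UV_\tau=U\Pi_\tau,\qquad V_\tau U=\Pi_\tau U.
\]
Thus $\Pi_\tau-V_\tau$ is a projection whose products with $U$ on both sides are zero. Consequently
$U':=U+\Pi_\tau-V_\tau$ is a smoothing projection with $UU'=U'U=U$. Moreover,
\[
V_\tau-U=(\Pi_\tau G_\tau-I)U\Pi_\tau+U(\Pi_\tau-I).
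\]
Since $U$ is smoothing, \eqref{F-4.2} shows that the norm of this operator from $(E,\|\cdot\|_{12})$
to $(E,\|\cdot\|_p)$ tends to $0$ for each $p$. Given $k$, we can therefore choose $\tau$ so that
\[
\|(U'-I)\xi\|_p\le k^{-1}\|\xi\|_{p+12},\qquad\xi\in E,\ p\le k.
\]
Start from $U_0:=0$ and repeat this step for $k=1,2,\dots$. The resulting projections satisfy
$U_kU_l=U_{\min\{k,l\}}$ and converge pointwise to $I$.
\end{proof}

\section{An alternating trace}\label{Sec-5}

We return to a general nuclear K\"othe space $\lambda$. For functions $h_1,\dots,h_4:\cI\to\{0,1\}$,
put $h_0:=1$ and
\[
\Delta_h(i_0,\dots,i_4):=\det\bigl[h_k(i_l)\bigr]_{k,l=0}^4 .
\]

\begin{definition}\label{D-5.1}
For a matrix $T=(T(i,j))$ we set
\begin{align}\label{F-5.1}
\Theta_h(T):=\sum_{i_0,\dots,i_4\in\cI}\Delta_h(i_0,\dots,i_4)\,
\tr\bigl(T(i_0,i_1)T(i_1,i_2)\cdots T(i_4,i_0)\bigr)
\end{align}
whenever the series converges absolutely.
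\end{definition}

\begin{lemma}\label{L-5.2}
If $\Pi$ is a finite rank projection on $\lambda$, then $\Theta_h(\Pi)=0$.
\end{lemma}

\begin{proof}
Write $\Pi$ as a finite sum of rank one operators. The pairing of a vector of $\lambda$ with a
continuous functional is an absolutely convergent series. Hence \eqref{F-5.1} converges absolutely,
even with $\Delta_h$ replaced by $1$. Regard $h_k$ as a multiplication operator, and let
$b_k:=\Pi h_k|_{\Pi\lambda}$. Expanding the determinant gives
\[
\Theta_h(\Pi)=\sum_{\sigma}\sgn(\sigma)\Tr(b_{\sigma(0)}\cdots b_{\sigma(4)}),
\]
where $\sigma$ runs over the permutations of $\{0,\dots,4\}$. A cyclic shift of five letters is
even, and $b_0=I$. So this sum equals
$5\sum_{\sigma}\sgn(\sigma)\Tr(b_{\sigma(1)}\cdots b_{\sigma(4)})$, now over the permutations of
$\{1,\dots,4\}$. A cyclic shift of four letters is odd and preserves the trace, so the last sum is zero.
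\end{proof}

\begin{definition}\label{D-5.3}
Let $N$ be admissible. We say that $h=(h_1,\dots,h_4)$ is \emph{adapted} to $N$ if there is a set
$\cF\subseteq\cI\times\cI$ with the following properties:
\begin{itemize}
\item[(a)] $\sum_{(i,j)\in\cF}N(i,j)N(j,i)<\infty$;
\item[(b)] if $\Delta_h(i_0,\dots,i_4)\ne0$, then $(i_k,i_l)\in\cF$ for some $k\ne l$.
\end{itemize}
\end{definition}

\begin{proposition}\label{P-5.4}
Let $P$ be a projection on $\lambda$ such that $P\lambda$ has the $\pi$-property. Then there is an
admissible $N$ such that $\Theta_h(P)=0$ for every $h$ adapted to $N$.
\end{proposition}

\begin{proof}
Let $\Pi_m$ be as in Definition \ref{D-2.1} for $P\lambda$. Then $T_m:=\Pi_mP$ are finite rank
projections on $\lambda$ that converge pointwise to $P$. By Lemma \ref{L-2.3}, both
$M(i,j):=\sup_m\|T_m(i,j)\|$ and $N:=M+M^2+M^3+M^4$ are admissible.

Let $h$ be adapted to $N$. Fix $k\ne l$, and let $s\in\{1,2,3,4\}$ be congruent to $l-k$ modulo $5$.
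The sum of $M(i_0,i_1)\cdots M(i_4,i_0)$ over all tuples with $(i_k,i_l)\in\cF$ equals
\[
\sum_{(i,j)\in\cF}M^s(i,j)M^{5-s}(j,i),
\]
which is finite by (a). Since $\Delta_h$ is bounded, (b) shows that the series \eqref{F-5.1} for the
$T_m$ have a common summable majorant. They converge term by term to the series for $P$. By
dominated convergence and Lemma \ref{L-5.2}, $\Theta_h(P)=\lim_m\Theta_h(T_m)=0$.
\end{proof}

We next describe a projection with non-zero alternating trace. The two-dimensional ingredient is
the model of Qi, Wu and Zhang \cite{QWZ}.

\begin{example}\label{E-5.5}
Let $\bT:=\bR/2\pi\bZ$, and let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. The vector
\[
v(\theta_1,\theta_2):=(\sin\theta_1,\ \sin\theta_2,\ 1-\cos\theta_1-\cos\theta_2)
\]
has no zero on $\bT^2$. Put $H:=v\cdot\sigma$ and $\hat v:=v/|v|$. The idempotent \eqref{F-3.1}
attached to $Z=\frac12(I+H)$ is the positive spectral projection of $H$, namely
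\[
f:=\tfrac12(I+\hat v\cdot\sigma).
\]
It has rank one and is real analytic. The point $(0,0,-1)$ is a regular value of $\hat v:\bT^2\to S^2$
whose only preimage is $0$, so $\hat v$ has degree $\pm1$. Since
$\tr(f\,df\,df)=\frac{\mathrm i}2\,\hat v\cdot(\partial_1\hat v\times\partial_2\hat v)\,
d\theta_1\wedge d\theta_2$, we have $\int_{\bT^2}\tr(f\,df\,df)=\pm2\pi\mathrm i$.

On $\bT^4$ define $\mathbf f(\theta):=f(\theta_1,\theta_2)\otimes f(\theta_3,\theta_4)\in M_4(\bC)$.
As $\mathbf f$ has rank one and commutes with $(d\mathbf f)^2$, we have
$\mathbf f(d\mathbf f)^2=\omega\mathbf f$ for a scalar $2$-form $\omega$. Because $f(df)f=0$, this form
is $\omega_1+\omega_2$, where $\omega_1,\omega_2$ are the forms $\tr(f\,df\,df)$ of the two factors.
Hence
\begin{align}\label{F-5.2}
\int_{\bT^4}\tr\bigl(\mathbf f(d\mathbf f)^4\bigr)=2\int_{\bT^4}\omega_1\wedge\omega_2=-8\pi^2 .
\end{align}
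For $I-\mathbf f$ the corresponding integral is $8\pi^2$, since $\tr((d\mathbf f)^4)=0$.

Write $\mathbf f(\theta)=\sum_{u\in\bZ^4}\hat{\mathbf f}(u)e^{\mathrm iu\cdot\theta}$. Let
$\kappa(u)\in M_8(\bR)$ be the matrix $\hat{\mathbf f}(u)$ regarded as a real linear map of
$\bC^4=\bR^8$. This identification is multiplicative and changes $\tr$ into $2\operatorname{Re}\tr$.
With $|u|:=\max_k|u^k|$, idempotency and analyticity give
\begin{align}\label{F-5.3}
\kappa*\kappa=\kappa,\qquad\|\kappa(u)\|\le Ce^{-c|u|}
\end{align}
for some $C,c>0$. Let $P_0(x,y):=\kappa(x-y)$ for $x,y\in\bZ^4$.
\end{example}

\begin{lemma}\label{L-5.6}
On $\bZ^4$ let $h_k(x):=\chi(x^k)$, where $\chi$ is the indicator function of the positive integers.
Then $\Theta_h(P_0)=-\pi^{-2}$ and $\Theta_h(I-P_0)=\pi^{-2}$.
\end{lemma}

\begin{proof}
Write a tuple as $(x,x+u_1,\dots,x+u_4)$. Then
\[
\Delta_h=\det\bigl[\chi(x^k+u_l^k)-\chi(x^k)\bigr]_{k,l=1}^4 .
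\]
The $k$th row depends on $x$ only through $x^k$. For $m\in\bZ$, the function
$s\mapsto\chi(s+m)-\chi(s)$ has constant sign and sum $m$. Therefore
\[
\sum_x\Delta_h=\det[u_1,\dots,u_4],\qquad\sum_x|\Delta_h|\le24\,|u_1|\cdots|u_4|.
\]
By \eqref{F-5.3} the series \eqref{F-5.1} converges absolutely. Put $v_l:=u_{l-1}-u_l$ for
$1\le l\le4$, with $u_0:=0$, and put $v_0:=u_4$. Then $\det[u_1,\dots,u_4]=\det[v_1,\dots,v_4]$, so
\begin{align*}
\Theta_h(P_0)&=2\operatorname{Re}\sum_{v_0+\dots+v_4=0}\det[v_1,\dots,v_4]\,
\tr\bigl(\hat{\mathbf f}(v_0)\hat{\mathbf f}(v_1)\cdots\hat{\mathbf f}(v_4)\bigr)\\
&=\frac2{(2\pi)^4}\operatorname{Re}\int_{\bT^4}\tr\bigl(\mathbf f(d\mathbf f)^4\bigr)=-\pi^{-2}
\end{align*}
by \eqref{F-5.2}. The same computation with $I-\mathbf f$ gives the second value.
\end{proof}

\section{A K\"othe space on a union of lattices}\label{Sec-6}

We now choose weights on countably many copies of $\bZ^4$. On each copy they vary so slowly that
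$P_0$ is continuous. Yet they record the direction of a lattice point, through the indices $p$ at
which their growth speeds up.

Enumerate all strictly increasing $9$-tuples of positive integers as
$(p_{n,1},\dots,p_{n,9})$, $n\in\bN$. Let $\gamma_n$ be the $n$th prime. Choose $R_n\ge2^{n+1}$ so
large that, for all $\rho\ge R_n$,
\begin{align}\label{F-6.1}
2p_{n,9}\le\sqrt\rho,\qquad(\log\rho)^{\gamma_n^8}\le\rho^{1/4},\qquad
\Bigl(\frac{\log\rho}{\log(\rho-\sqrt\rho)}\Bigr)^{\gamma_n^8}\le2 .
\end{align}
Let $\psi_1,\dots,\psi_8$ be the eight linear forms $x\mapsto\pm x^k$ on $\bZ^4$.

\begin{definition}\label{D-6.1}
Let $\cI:=\bN\times\bZ^4$, $\cI_n:=\{n\}\times\bZ^4$ and $d:=8$. For $i=(n,x)$ put
\[
\rho(i):=\max\{|x|,R_n\},\qquad t(i):=\log\rho(i)>1,
\]
and for $1\le r\le8$ put
\[
m_r(i):=p_{n,r+1}-(p_{n,r+1}-p_{n,r})\frac{\max\{\psi_r(x),0\}}{\rho(i)}\in[p_{n,r},p_{n,r+1}].
\]
For $p\in\bN$ define
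\begin{align}\label{F-6.2}
\nu_p(i):=\#\{r:m_r(i)\le p\},\qquad
\ell_p(i):=p\,t(i)^{\gamma_n^{\nu_p(i)}},\qquad a_p(i):=e^{\ell_p(i)}.
\end{align}
From now on $\lambda$ is the K\"othe space with this matrix, and $P$ is the real matrix that equals
$P_0$ on each $\cI_n\times\cI_n$ and vanishes elsewhere.
\end{definition}

Note that $m_1(i)\le\dots\le m_8(i)$, and that
\begin{align}\label{F-6.3}
\ell_p(i)/p\ \text{ is non-decreasing in $p$ and is at least }t(i).
\end{align}
Also, $\sum_{i\in\cI_n}\rho(i)^{-5}$ is at most an absolute constant times $1/R_n$, so
\begin{align}\label{F-6.4}
\sum_{i\in\cI}e^{-5t(i)}<\infty.
\end{align}
In particular, $t$ is bounded only on finite subsets of $\cI$.

\begin{proposition}\label{P-6.2}
The space $\lambda$ is nuclear, and $P$ is a projection on $\lambda$.
\end{proposition}

\begin{proof}
By \eqref{F-6.3}, $a_p(i)/a_{p+5}(i)\le e^{-5t(i)}$. So \eqref{F-2.1} follows from \eqref{F-6.4}.

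For $i=(n,x)$ and $j=(n,y)$ we claim that
\begin{align}\label{F-6.5}
a_p(i)\le e^{p|x-y|^{1/2}}a_{2p}(j).
\end{align}
If $|x-y|>\sqrt{\rho(i)}$, then the second condition in \eqref{F-6.1} gives
$\ell_p(i)\le p\rho(i)^{1/4}\le p|x-y|^{1/2}$, and \eqref{F-6.5} holds.

Suppose that $|x-y|\le\sqrt{\rho(i)}$. We have $|\rho(i)-\rho(j)|\le|x-y|$ and
$|\psi_r(y)|\le\rho(j)$. Hence, by the first condition in \eqref{F-6.1},
\[
|m_r(i)-m_r(j)|\le p_{n,9}\,\frac{2|x-y|}{\rho(i)}\le1 .
\]
It follows that $\nu_p(i)\le\nu_{p+1}(j)\le\nu_{2p}(j)$. By the third condition in \eqref{F-6.1},
$t(i)^\alpha\le2t(j)^\alpha$ for $0\le\alpha\le\gamma_n^8$. Thus $\ell_p(i)\le\ell_{2p}(j)$, and
\eqref{F-6.5} holds again.

By \eqref{F-6.5} and Young's convolution inequality on each $\cI_n$,
\[
\|P\xi\|_p\le\Bigl(\sum_{u\in\bZ^4}\|\kappa(u)\|e^{p|u|^{1/2}}\Bigr)\|\xi\|_{2p}.
\]
The constant is finite by \eqref{F-5.3}, which also gives $P^2=P$.
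\end{proof}

\section{Absence of finite-dimensional decompositions}\label{Sec-7}

For $n\in\bN$ let $h^{(n)}$ consist of the functions $h_1,\dots,h_4$ of Lemma \ref{L-5.6} on $\cI_n$,
extended by $0$ to the rest of $\cI$. Since $P$ is block diagonal, only tuples in $\cI_n$ contribute
to $\Theta_{h^{(n)}}(P)$, and similarly for $I-P$. Hence
\begin{align}\label{F-7.1}
\Theta_{h^{(n)}}(P)=-\pi^{-2},\qquad\Theta_{h^{(n)}}(I-P)=\pi^{-2},\qquad n\in\bN.
\end{align}
It remains to show that every admissible matrix has some $h^{(n)}$ adapted to it. Fix an admissible
$N$ with modulus $\ffi$, and put $q_0:=\max\{4\ffi(1),20\}$. For $p\ge q_0$ let
\[
\cF_p:=\{(i,j)\in\cI\times\cI:4\ell_{\ffi(p)}(j)\le\ell_p(i)\}.
\]

\begin{lemma}\label{L-7.1}
For every $p\ge q_0$ we have $\sum_{(i,j)\in\cF_p}N(i,j)N(j,i)<\infty$.
\end{lemma}

\begin{proof}
Estimate $N(i,j)$ with the index $p$ and $N(j,i)$ with the index $1$. This gives
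\[
N(i,j)N(j,i)\le C_pC_1\exp\bigl(\ell_{\ffi(p)}(j)-\ell_p(i)+\ell_{\ffi(1)}(i)\bigr).
\]
By \eqref{F-6.3}, $\ell_{\ffi(1)}(i)\le\ell_p(i)/4$. So for $(i,j)\in\cF_p$ the exponent is at most
\[
-\tfrac12\ell_p(i)\le-\tfrac14\ell_p(i)-\ell_{\ffi(p)}(j)\le-5t(i)-5t(j).
\]
The assertion follows from \eqref{F-6.4}.
\end{proof}

\begin{proposition}\label{P-7.2}
There is an $n$ such that $h^{(n)}$ is adapted to $N$.
\end{proposition}

\begin{proof}
Let $q_1:=\ffi(q_0)$ and $q_2:=\ffi(q_1)$. Choose $n$ such that
\begin{align}\label{F-7.2}
p_{n,1}>q_2,\qquad p_{n,r+1}>\ffi(p_{n,r})\quad(1\le r\le8).
\end{align}
Put $s_0:=p_{n,9}$, $s_1:=\ffi(s_0)$, $s_2:=\ffi(s_1)$ and $K:=4s_2$. Let $\cF'$ be the union of the
sets $\cF_p$ and their transposes for
\[
p\in\{q_0,\,q_1,\,p_{n,1},\dots,p_{n,8},\,s_0,\,s_1\}.
\]
By Lemma \ref{L-7.1}, $\cF'$ satisfies condition (a) of Definition \ref{D-5.3}, and so does its union
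with any finite set. We show that such a union satisfies (b). A tuple with $\Delta_{h^{(n)}}\ne0$ has
at least one entry in $\cI_n$, so there are two cases.

\medskip
\emph{Case 1: some entry lies outside $\cI_n$.}\enspace
It suffices to show that only finitely many pairs $(i,j)$ with $i\in\cI_n$ and $j\notin\cI_n$ lie
outside $\cF'$. Let $(i,j)$ be such a pair, with $j\in\cI_{n'}$. Then
\begin{align}\label{F-7.3}
\ell_{q_0}(i)<4\ell_{q_1}(j)<16\ell_{q_2}(i),\qquad
\ell_{s_0}(i)<4\ell_{s_1}(j)<16\ell_{s_2}(i).
\end{align}
Put $\gamma:=\gamma_n^8$. By \eqref{F-6.2}, $\ell_p(i)=p\,t(i)$ for $p\le q_2$, and
$\ell_p(i)=p\,t(i)^\gamma$ for $p\ge s_0$. Write $\ell_{q_1}(j)=q_1t(j)^\alpha$ and
$\ell_{s_1}(j)=s_1t(j)^\beta$, where $\alpha,\beta$ are powers of $\gamma_{n'}$, possibly equal to $1$.
Then \eqref{F-7.3} gives
\[
K^{-1}\le\frac{t(j)^\alpha}{t(i)}\le K,\qquad K^{-1}\le\frac{t(j)^\beta}{t(i)^\gamma}\le K,
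\]
and hence $t(j)^{|\beta-\alpha\gamma|}\le K^{1+\gamma}$. The prime $\gamma_n$ divides $\alpha\gamma$ but
not $\beta$, so $|\beta-\alpha\gamma|\ge1$. Thus $t(j)\le K^{1+\gamma}$, which leaves finitely many $j$.
For each of them, $t(i)\le Kt(j)^\alpha$ leaves finitely many $i$.

\medskip
\emph{Case 2: all entries lie in $\cI_n$.}\enspace
Let $i=(n,x)$ be an entry with the largest $|x|$. After setting aside finitely many tuples, we may
assume that $|x|\ge R_n$ and $t(i)\ge K$. Choose $r$ with $\psi_r(x)=|x|$, say $\psi_r(x)=\pm x^k$, and
put $p:=p_{n,r}$. Then $m_r(i)=p$, so $\nu_p(i)\ge r$.

Since the determinant is non-zero and $h_0=1$, the function $h_k$ is not constant on the tuple. So
there is another entry $j=(n,y)$ with $h_k(j)\ne h_k(i)$, and this forces $\psi_r(y)\le0$. Then
$m_r(j)=p_{n,r+1}>\ffi(p)$ by \eqref{F-7.2}, so $\nu_{\ffi(p)}(j)\le r-1$. As $t(j)\le t(i)$,
\[
4\ell_{\ffi(p)}(j)\le K\,t(i)^{\gamma_n^{r-1}}\le t(i)^{\gamma_n^r}\le\ell_p(i).
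\]
Hence $(i,j)\in\cF_p\subseteq\cF'$.

\medskip
Adding to $\cF'$ the exceptional pairs of Case 1 and the pairs of entries of the exceptional tuples
of Case 2, we obtain a set $\cF$ that satisfies both (a) and (b).
\end{proof}

The solution of Pe\l czy\'nski's problem now follows.

\begin{theorem}\label{T-7.3}
Let $\bK=\bR$ or $\bC$. The space $\lambda$ of Definition \ref{D-6.1} is a nuclear Fr\'echet space with
a basis, and
\[
\lambda=P\lambda\oplus(I-P)\lambda
\]
is a topological direct sum in which neither summand has the $\pi$-property. In particular, neither
summand has a finite-dimensional decomposition or a basis.
\end{theorem}

\begin{proof}
The nuclearity and the decomposition are given by Proposition \ref{P-6.2}. Suppose that $P\lambda$ has
the $\pi$-property, and take $N$ from Proposition \ref{P-5.4}. By Proposition \ref{P-7.2} some
$h^{(n)}$ is adapted to $N$. Hence $\Theta_{h^{(n)}}(P)=0$, contrary to \eqref{F-7.1}. The same
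argument applies to $I-P$.
\end{proof}

\begin{corollary}\label{C-7.4}
There is a nuclear Fr\'echet space with a continuous norm and the bounded approximation property
that has no finite-dimensional decomposition. It is complemented in a nuclear K\"othe space, but it
is not isomorphic to a complemented subspace of any nuclear K\"othe space with a regular matrix.
\end{corollary}

\begin{proof}
Take $E:=P\lambda$. The compressions to $E$ of the partial sum projections of $\lambda$ converge
pointwise to the identity, so $E$ has the bounded approximation property. The other assertions follow
from Theorems \ref{T-7.3} and \ref{T-4.2}.
\end{proof}

\begin{remark}\label{R-7.5}
(1)\enspace
By \eqref{F-6.3} we have $a_p^2\le a_1a_{2p}$, so the matrix \eqref{F-6.2} belongs to the class
$(d_1)$. Thus the regularity hypothesis cannot be removed from the theorem of Dronov and Kaplitskii
\cite{DK}, nor from Theorem \ref{T-4.2}.

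(2)\enspace
Theorem \ref{T-4.2} gives a finite-dimensional decomposition and not a basis. We do not decide whether
a basis exists for every regular matrix. Our construction also says nothing about the problem of
whether any two bases of a nuclear Fr\'echet space are quasi-equivalent.
\end{remark}

\end{document}
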